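\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\sR}{\mathsf R}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title{Soliton resolution near the one-dimensional Fermi sea for the Hartree equation with contact interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
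\maketitle

\begin{abstract}
We determine the long time behaviour of localized perturbations of the zero temperature Fermi sea, for the Hartree equation on the line with repulsive contact interaction. For every small perturbation, the density resolves into at most two dark solitons and a remainder tending uniformly to zero. For perturbations of any size and almost every amplitude, the state returns locally to the Fermi sea away from finitely many rays.
\end{abstract}

\section{Introduction}

Put $D=-i\partial_x$ and let $\Pi=\one_{[-1,1]}(D)$ be the projection on $L^2(\R)$ with kernel
\[
\Pi(x,y)=\frac{\sin(x-y)}{\pi(x-y)} .
\]
This is the \emph{Fermi sea}, the ground state of a free Fermi gas of density $1/\pi$. For any $\kappa>0$ it is a stationary solution of the Hartree equation with contact interaction
\begin{equation}\label{hartree}
i\partial_t\gamma=[D^2+V,\gamma],\qquad V=2\kappa\rho,\qquad \rho(t,x)=\gamma(t;x,x)-\frac1\pi ,
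\end{equation}
whose unknown is an operator $0\le\gamma(t)\le1$. We ask whether the gas returns to $\Pi$ after a localized perturbation.

The stability problem for homogeneous states of the Hartree equation was formulated by Lewin and Sabin \cite{LS1,LS2}, who proved scattering in dimension two for sufficiently smooth momentum distributions. Further scattering results in dimensions $d\ge2$ are in \cite{CHP2,CS}. At zero temperature, global well-posedness with contact interaction is known for $d=2,3$ \cite{CHP1}, and Hadama \cite{Ha} proved scattering for $d=3$. These scattering theorems use a linear stability condition of Penrose type and the dispersion available for $d\geq2$. On the line, where \eqref{hartree} is also known as the Alber equation, linear damping under such a condition was proved in \cite{AAPS}.

Neither ingredient is available for the one-dimensional Fermi sea. The cubic interaction is of long range. The Penrose condition fails for every $\kappa>0$, because the linearized equation has an undamped branch of oscillations, the zero sound (compare \cite{NY} for Coulomb plasmons). We are not aware of any nonlinear long time result in this case. We show that the Fermi sea is asymptotically stable up to the emission of at most two solitons, and that arbitrarily small perturbations can emit them.

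Some notation is needed for the statement.

\begin{definition}
An operator $0\le\gamma\le 1$ is \emph{admissible} if
\begin{equation}\label{adm}
\gamma=(1+A)\Pi(1+A)^*+M,
\end{equation}
where $A$ and $M=M^*$ have kernels in the Schwartz space $\cS(\R^2)$.
\end{definition}

The states obtained from $\Pi$ by adding or removing finitely many Schwartz orbitals are admissible. So are those obtained by applying a Schwartz potential for a finite time.

For a kernel $K$, write $K_>(x,y)=K(x,y)\one_{y>x}$. For $\xi$ in the upper half-plane $\C_+$, set
\begin{equation}\label{lambda}
\ell(\xi)=\int_{-1}^1\frac{dp}{\xi-p},\qquad \lambda(\xi)=\xi+\frac{\kappa}{2\pi}\ell(\xi),\qquad L=D-i\kappa\gamma_> .
\end{equation}
We will see that $L\psi=\lambda(\xi)\psi$ has exactly one solution for which $e^{-i\xi x}\psi-1$ decreases rapidly as $x\to+\infty$. There is then a number $a(\xi)$ such that $e^{-i\xi x}\psi-a(\xi)\in L^2(-\infty,0)$. The function $\lambda'a$ is holomorphic in $\C_+$ and smooth up to $\R\setminus\{\pm1\}$.

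\begin{definition}
An admissible $\gamma$ is \emph{regular} if $\lambda'a$ has no zero of infinite order on $\R\setminus\{\pm1\}$.
\end{definition}

\begin{theorem}\label{main}
Let $\gamma_0$ be admissible and let $\gamma(t)$ be the global solution of \eqref{hartree} with $\gamma(0)=\gamma_0$.
\begin{itemize}
\item[(a)] If $\gamma_0$ is regular, then $a$ has finitely many zeros $\zeta_j=v_j+i\beta_j$, $1\le j\le N$, in $\C_+$. There is $C>0$ such that, for every $R>0$,
\[
\gamma(t;x,y)-\Pi(x,y)\longrightarrow0\qquad(|t|\to\infty)
\]
uniformly on the set where $|x-y|\le R$ and $|x-2v_jt|\ge C\log|t|$ for all $j$.
\item[(b)] If in addition the $\zeta_j$ are simple and the $v_j$ are distinct, there are bounded functions $y_j(t)$ such that, for $2<p\le\infty$,
\begin{equation}\label{resolution}
\lim_{|t|\to\infty}\Big\|\rho(t,x)+\frac1\kappa\sum_{j=1}^N\beta_j^2\sech^2\big(\beta_j(x-2v_jt-y_j(t))\big)\Big\|_{L^p_x}=0 .
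\end{equation}
\item[(c)] If $A$ and $M$ lie in a sufficiently small neighbourhood of $0$ in $\cS(\R^2)$, the hypotheses of (a) and (b) hold and $N\le2$. Each of the values $N=0,1,2$ occurs in every such neighbourhood.
\item[(d)] For any admissible $\gamma_0$, the admissible operator $\Pi+s(\gamma_0-\Pi)$ is regular for almost every $s\in[0,1]$.
\end{itemize}
\end{theorem}

\begin{remark}
Equation \eqref{hartree} is the vector nonlinear Schr\"odinger equation of Manakov \cite{Ma} with a continuum of components, and $L$ is the scalar form of its Lax operator, as in Zakharov \cite{Za}. Conformal maps such as $\lambda$ occur in the reductions of the Benney equations \cite{GT}. Self-consistent solitons on backgrounds with finitely many components were constructed in \cite{DMKM}. For one component, long time asymptotics were obtained by Riemann--Hilbert steepest descent in \cite{CJ}. Our argument instead compares two Hardy spaces, an idea related to the duality method of Volberg and Yuditskii \cite{VY} for Jacobi matrices. It tolerates poles and zeros of $a$ on the real axis.
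\end{remark}

\begin{remark}
The proof uses compactness and gives no rate of decay. We do not prove that the shifts $y_j(t)$ converge. For large data, we do not treat non-regular states, and we do not describe the strips excluded in (a) when the hypothesis of (b) fails.
\end{remark}

Section \ref{s2} constructs the flow and studies the free Lax operator. Section \ref{s3} builds two triangular operators that intertwine the free and the interacting Schr\"odinger evolutions. Section \ref{s4} uses them to identify the local limits of $\gamma(t)$. Section \ref{s5} locates the zeros of $a$ and completes the proof of Theorem \ref{main}.

We write $\hat f(\xi)=\int e^{-i\xi x}f\,dx$, $e_\xi(x)=e^{i\xi x}$, $\jp x=(1+|x|^2)^{1/2}$ and $Q=\gamma-\Pi$. Scalar products are antilinear in the first argument. The symbol $H^2_+$ denotes the Hardy space of $\C_+$, so that $f$ is supported in $(-\infty,y]$ exactly when $\hat f\in e^{-i\xi y}H^2_+$. For outer functions and weighted estimates we refer to \cite{Ga}.

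\section{The Hartree flow and its Lax operator}\label{s2}

\begin{proposition}\label{gwp}
For admissible $\gamma_0$, equation \eqref{hartree} has a unique global solution with $\rho\in C(\R;\cS)$. It equals $U(t)\gamma_0U(t)^*$, where $U$ is the unitary propagator of $H=D^2+V$. It is admissible, with $A,M\in C^1(\R;\cS)$. Moreover
\begin{equation}\label{apriori}
\sup_{t\in\R}\Big(\|\rho(t)\|_{2}+\|\gamma(t;\cdot,\cdot)\|_{C^{1/2}(\R^2)}+\sup_x\|\gamma(t;x,\cdot)\|_2\Big)<\infty .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\chi\in C_c^\infty$ equal to $1$ on $[-1,1]$. For a given $V$, the operator $U\gamma_0U^*$ has the form \eqref{adm} with
\begin{equation}\label{system}
i\partial_tA=[D^2,A]+V(\chi(D)+A),\qquad i\partial_tM=[D^2+V,M].
\end{equation}
So we must solve \eqref{system} with $V(x)=2\kappa(A\Pi+\Pi A^*+A\Pi A^*+M)(x,x)$. Put $X_s=\|A\|_{H^s_xL^2_y}+\|M\|_{H^s_xH^1_y}$. For integers $s\ge1$, the Sobolev product estimates give
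\begin{equation}\label{tame}
\|V\|_{H^s}\le C_s\big(1+\|A\Pi\|_{L^\infty_xL^2_y}\big)X_s .
\end{equation}
Hence the system is locally well posed in the norm $X_1$. While $X_1$ stays bounded, Gronwall's lemma bounds all Sobolev norms of $A,M$, and then inductively those of $x^kA,x^kM$, each inequality being linear in the new norm. Thus $V\in\cS$, and the linear equations \eqref{system} keep $A,M$ in $\cS$.

Next,
\[
\frac d{dt}\Tr\,(D^2-1)Q=-i\Tr\,[D^2,V]\gamma=-\int V\partial_t\rho ,
\]
so $\Tr(D^2-1)Q+\kappa\|\rho\|_2^2$ is conserved. Since $Q\le0$ on the range of $\Pi$, the trace is at least $\frac34\Tr PD\gamma DP$, where $P=\one_{|D|>2}$. Therefore $\|\rho\|_2$ is bounded, and $x\mapsto\gamma^{1/2}P\delta_x$ is bounded in $H^1(\R;L^2)$. The map $x\mapsto\gamma^{1/2}(1-P)\delta_x$ is bounded with bounded derivative. As $\gamma(x,y)=\langle\gamma^{1/2}\delta_x,\gamma^{1/2}\delta_y\rangle$, we obtain \eqref{apriori} on the interval of existence, and also a bound for $V'$ in $L^2+L^\infty$.

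Multiplication by $V$ is thus uniformly bounded on $H^1$, so $\|M\|_{H^1_xH^1_y}\le Ce^{C|t|}$. The diagonal of $(1+A)\Pi(1+A)^*=\gamma-M$ then controls $\|A\Pi\|_{L^\infty_xL^2_y}$. By \eqref{tame} and Gronwall's lemma, $X_1$ cannot blow up.
\end{proof}

Differentiating the factor $\one_{y>x}$ gives $[H,\gamma_>]=[H,\gamma]_>+2\rho_x$. Since $[H,D]=iV_x=2i\kappa\rho_x$, we obtain the Lax equation
\begin{equation}\label{lax}
i\partial_tL=[H,L].
\end{equation}
For $\gamma=\Pi$ the Lax operator is $L_0=\lambda(D)$, with boundary values taken from $\C_+$. In general $L=L_0-i\kappa Q_>$ with $Q_>$ Hilbert--Schmidt. So $L$ is closed on the domain $\{f\in L^2:\lambda\hat f\in L^2\}$ of $L_0$.

We have
\[
\lambda'(\xi)=\frac{\xi^2-\xi_0^2}{\xi^2-1},\qquad \xi_0=\sqrt{1+\kappa/\pi}.
\]
Put $\lambda_0=\lambda(\xi_0)$. As $\xi$ increases along $\R$, the point $\lambda(\xi)$ runs from $-\infty$ to $-\lambda_0$ and back, then along the line $\im z=-\kappa/2$, then from $+\infty$ to $\lambda_0$ and back. By the argument principle, $\lambda$ maps $\C_+$ conformally onto
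\[
\Omega=\{\im z>-\kappa/2\}\setminus\{z\in\R:|z|\ge\lambda_0\}.
\]
The two sides of the slits define a real analytic involution $\sigma$ of $\{\xi\in\R:|\xi|>1\}$, with $\lambda\circ\sigma=\lambda$ and $\sigma'<0$. It exchanges $\pm(1,\xi_0)$ with $\pm(\xi_0,\infty)$. The pairs $(\xi,\sigma(\xi))$ correspond to zero sound, whose speed at long wavelength is $2\xi_0$. We set
\[
\HH=\overline{\C_+}\setminus\{\pm1\},\qquad \R_*=\R\setminus\{\pm1,\pm\xi_0\}.
\]

\begin{lemma}\label{green}
For $\xi\in\HH$ there is a function $g_\xi$ on $[0,\infty)$ with
\[
\int_0^\infty g_\xi(s)e^{i\eta s}ds=\frac1{\lambda(\eta)-\lambda(\xi)}\quad(\im\eta>\im\xi),\qquad |g_\xi(s)e^{i\xi s}|\le C\jp s^3 ,
\]
where $C$ depends only on $\kappa$. Moreover $\partial_\xi g_\xi=\lambda'(\xi)\,g_\xi*g_\xi$.
\end{lemma}

\begin{proof}
Let $0<\varepsilon\le1$ and $\im\eta\ge\im\xi+\varepsilon$. Koebe's quarter theorem gives
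\[
|\lambda(\eta)-\lambda(\xi)|\ge\tfrac14\varepsilon|\lambda'(\eta)|\ge c\varepsilon^2 .
\]
Put $z=\re\lambda(\xi)+i(\im\xi-1)$. Since $|\im\ell|\le\pi$, the numbers $\lambda(\eta)-\lambda(\xi)$ and $\eta-z$ differ by at most $C\log(2/\varepsilon)$. The difference of their reciprocals therefore has $L^1$ norm at most $C\varepsilon^{-3}$ on each horizontal line in this region. Since $(\eta-z)^{-1}$ is the transform of $-ie^{-izs}$, Fourier inversion gives $g_\xi$ with
\[
|g_\xi(s)e^{i\xi s}|\le1+C\varepsilon^{-3}e^{\varepsilon s}.
\]
Take $\varepsilon=1/\jp s$. The last assertion follows from $g_\xi-g_{\xi'}=(\lambda(\xi)-\lambda(\xi'))\,g_\xi*g_{\xi'}$.
\end{proof}

\section{Jost solutions and the associated triangular operators}\label{s3}

Write $Q=q+q^*$, where $q$ is the sum of $A\Pi$ and a Schwartz kernel. In this section, constants depend on finitely many Schwartz seminorms of these data. Put $d(\xi)=\min(1,|\xi^2-1|)$. For real $\xi$, we understand $\gamma_>e_\xi$ as a limit from $\C_+$.

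\begin{proposition}\label{jost}
For $\xi\in\HH$, the equation $L\psi=\lambda(\xi)\psi$ has a unique solution $\psi(\cdot,\xi)=e_\xi(1+m)$ with $m$ rapidly decreasing at $+\infty$. It is holomorphic in $\C_+$ and smooth on $\HH$, and $|m|\le C|\ell(\xi)|\jp x^4$.

Put $f_\xi=i\kappa Q_>\psi$. The function $\hat f_\xi(\eta)$ is smooth for $\xi,\eta\in\HH$ with $\im\eta=\im\xi$, and
\begin{equation}\label{fbounds}
\begin{gathered}
|\hat f_\xi(\eta)|\le C\jp{\ell(\xi)}\jp{\ell(\eta)},\qquad |\hat f_\xi(\xi)|\le C|\ell(\xi)|\jp{\ell(\xi)},\\
|\partial_\xi^j\hat f_\xi(\eta)|\le C_j\,d(\xi)^{-j-1}\jp{\ell(\eta)} .
\end{gathered}
\end{equation}
Define
\begin{equation}\label{ab}
a(\xi)=1-\frac{i\hat f_\xi(\xi)}{\lambda'(\xi)},\qquad b(\xi)=-\frac{i\hat f_\xi(\sigma(\xi))}{\lambda'(\sigma(\xi))},
\end{equation}
with $b=0$ on $(-1,1)$. For $\xi\in\C_+$ we have $m-(a-1)\one_{x<0}\in L^2$. For $\xi\in\R_*$,
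\begin{equation}\label{asym}
\psi-e_\xi-\one_{x<0}\big((a-1)e_\xi+b\,e_{\sigma(\xi)}\big)\in L^2 .
\end{equation}
In both cases the norm is locally bounded in $\xi$.
\end{proposition}

\begin{proof}
We have $(A\Pi)(x,y)=\frac1{2\pi}\int_{-1}^1\alpha(x,p)e^{ip(x-y)}dp$ with $\alpha\in\cS$. So $q$ and its derivatives are $O(\jp x^{-n}\jp y^{-1})$ for every $n$. Define
\[
P(x,\xi)=\int_x^\infty q(x,y)e^{i\xi(y-x)}dy,\qquad \tilde P(x,\xi)=\int_{-\infty}^x\overline{q(x,y)}e^{i\xi(x-y)}dy .
\]
Each is the sum of a Cauchy integral over $[-1,1]$ with smooth density and a half-line Fourier transform of a Schwartz function. Hence both are $O(|\ell(\xi)|\jp x^{-n})$, and their $j$-th derivatives in $\xi$ are $O(d(\xi)^{-j-1}\jp x^{-n})$.

By Lemma \ref{green}, on functions $e_\xi m$ with $m$ rapidly decreasing at $+\infty$, the inverse of $L_0-\lambda(\xi)$ is
\[
G_\xi f(x)=\int_x^\infty g_\xi(z-x)f(z)\,dz .
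\]
Our equation is thus $\psi=e_\xi+G_\xi f_\xi$, that is,
\begin{equation}\label{volterra}
m(x)=m_0(x)+\int_x^\infty\mathcal V(x,y)m(y)\,dy,\qquad m_0=i\kappa\,e_{-\xi}G_\xi Q_>e_\xi ,
\end{equation}
where, uniformly in $\xi$,
\[
|\mathcal V(x,y)|\le C_n\int_x^y\jp{z-x}^3\big(\jp z^{-n}+\jp y^{-n}\big)dz .
\]
Let $w(x)=\jp x^{k}$ for $x<0$ and $w(x)=\jp x^{-k'}$ for $x\ge0$, with any $k\ge4$ and $k'\ge2$. Then
\[
|\mathcal V(x,y)|\,w(y)\le Cw(x)\jp y^{-2}.
\]
The bound on $P$ and one integration by parts in $(q^*)_>e_\xi$ give $|m_0|\le C|\ell(\xi)|w$. Volterra iteration yields a unique solution, and $|m|\le C|\ell(\xi)|w$. Differentiating \eqref{volterra} and increasing $k$ at each step gives $|\partial_\xi^jm|\le Cd(\xi)^{-j-1}w$.

The smoothness of $\hat f_\xi(\eta)$ and the bounds \eqref{fbounds} now follow from
\begin{equation}\label{fhat}
\begin{split}
\hat f_\xi(\eta)=i\kappa\int e^{i(\xi-\eta)x}\Big[&P(x,\xi)+\tilde P(x,\eta)(1+m(x))\\
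&+\int_x^\infty q(x,y)e^{i\xi(y-x)}m(y)\,dy\Big]dx .
\end{split}
\end{equation}
Finally, replace $g_\xi(s)$ by $g_\xi(s)e^{-\varepsilon s}$ and let $\varepsilon\to0$. In $\cS'$ this gives
\begin{equation}\label{mhat}
\hat m(\eta-\xi)=\frac{\hat f_\xi(\eta)}{\lambda(\eta+i0)-\lambda(\xi)} .
\end{equation}
The right side has a simple pole at $\eta=\xi$, and another at $\eta=\sigma(\xi)$ if $\xi$ is real with $|\xi|>1$. After subtraction of the polar parts it lies in $L^2$. Since the transform of $\one_{x<0}$ is $i/(\eta+i0)$, the last assertions follow.
\end{proof}

\begin{remark}\label{outer}
By \eqref{fbounds}, $a\to1$ at $\pm1$ and at $\infty$. Suppose that $\gamma$ is regular. Near each real point $\xi_1$ we then have $a=(\xi-\xi_1)^k(c+o(1))$ in $\overline{\C_+}$, with $c\ne0$ and $k\ge-1$. So $a$ has finitely many zeros in $\overline{\C_+}$. It is the product of a finite Blaschke product $B$, finitely many factors $((\xi-\xi_1)/(\xi+i))^k$, and a function bounded above and below in modulus. In particular $a/B$ is outer.
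\end{remark}

Let $\mathcal D=\{u:\hat u\in C_c^\infty(\R_*)\}$ and put
\[
W_+u=\frac1{2\pi}\int\hat u(\xi)\psi(\cdot,\xi)\,d\xi\quad(u\in\mathcal D),\qquad \omega(\xi)=\frac{(\xi^2-1)^4(\xi^2-\xi_0^2)}{(\xi+i)^{12}} .
\]

\begin{lemma}\label{bounded}
The operator $W_+\omega(D)$ extends boundedly to $L^2$, and $LW_+=W_+\lambda(D)$ on $\mathcal D$. If $\hat u\in e^{-i\xi y}B_1^{-1}H^2_+$ for a finite Blaschke product $B_1$, then
\begin{equation}\label{triangular}
(W_+\omega(D)u)(x)=i\sum_{B_1(\zeta)=0}\Res_{\zeta}\big(\omega\,\hat u\,\psi(x,\cdot)\big)\qquad(x>y).
\end{equation}
In particular $W_+\omega(D)$ preserves each space $L^2(-\infty,y)$.
\end{lemma}

\begin{proof}
Write $\omega=\omega_1\omega_2$ with $\omega_2=(\xi^2-\xi_0^2)/(\xi+i)^2$. For $\varphi\in C_c^\infty(\R_*)$, the function
\[
\mathcal C\varphi(\eta)=\int\frac{\omega_2(\xi)\varphi(\xi)}{\lambda(\eta)-\lambda(\xi)}\,d\xi
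\]
is continuous on $\overline{\C_+}$ and belongs to $H^2_+$. In the variable $z=\lambda(\xi)$, it is a Cauchy integral over $\Gamma=\R\cup(\R-i\kappa/2)$.

The weight $\varpi(z)=1+|z^2-\lambda_0^2|^{-1/2}$ satisfies the $A_2$ condition on $\R$ and is bounded on the other line. Hence both boundary values of the Cauchy integral are bounded operators on $L^2(\Gamma,\varpi|dz|)$. On $\R_*$ we have
\[
\jp\ell^2\le C\varpi(\lambda)|\lambda'|,\qquad |\omega_2|^2\varpi(\lambda)\le C|\lambda'| .
\]
Changing variables on the five intervals of $\R_*$, we get $\|\jp\ell\,\mathcal C\varphi\|_2\le C\|\varphi\|_2$.

By \eqref{fbounds} with $j\le2$, we can write
\[
\omega_1(\xi)\hat f_\xi(\eta)=\int e^{is\xi}F_s(\eta)\,ds,\qquad |F_s|\le C\jp s^{-2}\jp\ell .
\]
By \eqref{mhat}, the Fourier transform of $(W_+-1)\omega(D)u$ is $\frac1{2\pi}\int F_s\,\mathcal C(e^{is\xi}\hat u)\,ds$. Its norm is at most $C\|u\|_2$.

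Integrating $L\psi=\lambda\psi$ against $\hat u$ gives $LW_+u=W_+\lambda(D)u$ in distributions. The right side is in $L^2$, so $W_+u$ is in the domain of $L$. Lastly, $\omega(1+m(x,\cdot))\in H^2_+$. Thus the integral formula for $W_+\omega(D)u$ holds for all $u\in L^2$, and closing the contour in $\C_+$ gives \eqref{triangular}.
\end{proof}

We now let $\gamma$ evolve by \eqref{hartree}.

\begin{lemma}\label{time}
The function $a$ does not depend on $t$, and $U(t)W_+(0)=W_+(t)e^{-itD^2}$ on $\mathcal D$. If $\zeta\in\C_+$ is a zero of $a$ and $h$ is holomorphic near $\zeta$, then
\[
\Psi_h(t)=\Res_{\xi=\zeta}\frac{h(\xi)e^{-i\xi^2t}\psi(t,\cdot,\xi)}{a(\xi)}
\]
belongs to $L^2$, and $\Psi_h(t)=U(t)\Psi_h(0)$.
\end{lemma}

\begin{proof}
Let $\xi\in\C_+$. By \eqref{volterra} and the equation $L\psi=\lambda\psi$, the function $m$ is $C^1$ in $t$ and smooth in $x$, with derivatives rapidly decreasing at $+\infty$. By \eqref{lax}, the function
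\[
Z=(i\partial_t-H)(e^{-i\xi^2t}\psi)=e^{-i\xi^2t}e_\xi\big(im_t+m_{xx}+2i\xi m_x-V(1+m)\big)
\]
satisfies $LZ=\lambda Z$. So $e_{-\xi}Z$ solves the homogeneous form of \eqref{volterra}, and $Z=0$. Translating this identity to $x=-\infty$ in distributions gives $\partial_ta=0$.

By continuity, $e^{-i\xi^2t}\psi$ solves the Schr\"odinger equation for $\xi\in\R_*$ as well. Thus $W_+(t)e^{-itD^2}u$ is a solution that is locally bounded in $L^2$, and it must equal $U(t)W_+(0)u$. The same argument applies to $\Psi_h$ once we know that $\Psi_h\in C(\R;L^2)$.

To prove this, fix $t$. The spectrum of $L_0$ is $\partial\Omega$, so that of $L$ in $\Omega$ is discrete, by the analytic Fredholm theorem. Choose a small circle $\mathcal T$ around $\zeta$ on which $a\ne0$ and $L-\lambda(\xi)$ is invertible.

Suppose first that $q$ has compact support in its first variable. Then $f_\xi$ and $Q_>e_\xi$ belong to $L^2$ and vanish for large positive $x$. Moving the contour in \eqref{mhat} to $\R$ gives $\psi=ae_\xi+(L_0-\lambda)^{-1}f_\xi$. Therefore
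\[
\psi/a=e_\xi+i\kappa(L-\lambda(\xi))^{-1}Q_>e_\xi .
\]
It follows that $\oint_{\mathcal T}(h\psi/a)\,d\xi$ lies in the range of the Riesz projection of $L$ for the contour $\lambda(\mathcal T)$.

For general $q$, use smooth truncations in the first variable. The Riesz projections have finite rank and converge in norm, while the contour integrals converge locally uniformly in $x$. Their $L^2$ norms stay bounded: otherwise a normalized subsequence would converge in $L^2$ to a unit vector, and locally to zero. So they converge in $L^2$, to an element of the range of the limiting projection. The same reasoning gives continuity in $t$.
\end{proof}

The antiunitary map $(Jf)(x)=\overline{f(-x)}$ commutes with $D$ and $\Pi$. The operator $\gamma^J(t)=J\gamma(-t)J$ also solves \eqref{hartree}, and $JL^*J$ is the Lax operator of $J\gamma J$. We define
\[
W_-=JW_+^JJ,
\]
where the superscript marks objects attached to $J\gamma J$. Lemmas \ref{bounded} and \ref{time} have mirror images for $W_-$. In particular $W_-\bar\omega(D)$ is bounded and preserves each $L^2(y,\infty)$, and $L^*W_-=W_-\bar\lambda(D)$.

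Define $\sR:\mathcal D\to\mathcal D$ by $\sR u=\frac1{2\pi}\int\hat u\,b\,e_{\sigma(\xi)}\,d\xi$. It commutes with $\lambda(D)$. Since $\sigma'=\lambda'/(\lambda'\circ\sigma)$, we have
\[
\sR^*\sR=r(D),\qquad \sR\sR^*=(r\circ\sigma)(D),\qquad r(\xi)=\frac{|\hat f_\xi(\sigma(\xi))|^2}{|\lambda'(\xi)\lambda'(\sigma(\xi))|},
\]
both symbols being zero on $(-1,1)$. By \eqref{fbounds},
\begin{equation}\label{rbound}
r+r\circ\sigma\le C\jp{\lambda(\xi)}^4\big(1+|\xi^2-\xi_0^2|^{-2}\big).
\end{equation}

A \emph{right packet} is a sequence $p_n$ with $\hat p_n=e^{-iT_n\Phi_n}F$, where $F\in C_c^\infty(\R_*)$, $T_n\to+\infty$, and the real phases $\Phi_n$ converge in $C^2$ on the support of $F$ to a function $\Phi$ with $\Phi'>0$. For a \emph{left packet} we require $\Phi'<0$. One integration by parts shows that a right packet tends to zero in $L^2(-\infty,y)$ for every $y$, and a left packet tends to zero in $L^2(y,\infty)$. Since $\sigma'<0$, the operators $\sR$ and $\sR^*$ exchange the two kinds. Below we write $a$ for $a(D)$, and similarly for other multipliers.

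\begin{lemma}\label{packets}
We have $a^J=a$. Up to errors tending to zero in $L^2$,
\begin{align*}
W_+p_n&=p_n+\sR p_n, & W_-p_n&=\bar a\,p_n &&\text{for right packets},\\
W_+p_n&=a\,p_n, & W_-p_n&=p_n-\sR^*p_n &&\text{for left packets}.
\end{align*}
\end{lemma}

\begin{proof}
On functions with spectrum in a fixed compact subset of $\R_*$, \eqref{asym} shows that $W_+$ differs from $1+\one_{x<0}(a-1+\sR)$ by a Hilbert--Schmidt operator. Packets tend weakly to zero, so the formulas for $W_+$ follow. Their mirror images are the formulas for $W_-$, with $\overline{a^J}$ in place of $\bar a$ and $\tilde\sR=J\sR^JJ$ in place of $-\sR^*$.

Let $I\subset\R_*$ be a compact interval. Take $u,v\in\mathcal D$, with $\hat u$ supported in $I$ and $\hat v$ supported in $I$ or in $\sigma(I)$. The relations $LW_+=W_+\lambda$ and $L^*W_-=W_-\bar\lambda$ show that
\[
\big\langle W_-e^{is\bar\lambda}v,\;W_+e^{is\lambda}u\big\rangle
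\]
is independent of $s\in\R$. As $\im\lambda$ is the same constant on both supports, we may replace $\lambda$ and $\bar\lambda$ by $\re\lambda$. We now equate the limits as $s\to\pm\infty$.

If $\hat v$ is supported in $I$, the two packets move in the same direction, and we get $\langle v,au\rangle=\langle v,a^Ju\rangle$. If it is supported in $\sigma(I)$, they move in opposite directions, and we get $\langle v,\sR u\rangle+\langle\tilde\sR v,u\rangle=0$. Hence $a^J=a$ and $\tilde\sR=-\sR^*$.
\end{proof}

\section{The local limits of $\gamma(t)$}\label{s4}

Let $\gamma_0$ be regular, and consider points $(t_n,x_n)$ with $|t_n|\to\infty$. Put
\[
T_n=(t_n^2+x_n^2)^{1/2},\qquad \theta_n(\xi)=\xi x_n-\xi^2t_n,\qquad U_n=e^{ix_nD}U(t_n).
\]
The operator $\gamma_n=U_n\gamma_0U_n^*$ has kernel $\gamma(t_n;x_n+x,x_n+y)$. We pass to a subsequence along which $\theta_n/T_n$ converges to a nonconstant polynomial $\theta$. By \eqref{apriori}, we may also assume that the kernels $\gamma_n$ converge locally uniformly to a kernel $\gamma_\infty$.

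For $\zeta=v+i\beta$ we have $\im\theta_n(\zeta)=\beta(x_n-2vt_n)$. We say that a zero $\zeta\in\C_+$ of $a$, of multiplicity $k$,
\[
\text{lies \emph{to the right} if }\ T_n^{k-1}e^{\im\theta_n(\zeta)}\to0,\qquad\text{lies \emph{to the left} if }\ T_n^{k-1}e^{-\im\theta_n(\zeta)}\to0 .
\]
We consider two situations.
\begin{itemize}
\item[(I)] Every zero lies to the right or to the left.
\item[(II)] There is a simple zero $\zeta=v+i\beta$ with $x_n=2vt_n$, and every other zero lies to the right or to the left.
\end{itemize}
We factor the Blaschke product of Remark \ref{outer} as $B=B_rB_lB_0$. The factors $B_r$ and $B_l$ contain the zeros lying to the right and to the left. The last factor is $B_0=1$ in case (I), and $B_0=(\xi-\zeta)/(\xi-\bar\zeta)$ in case (II).

\begin{proposition}\label{isometry}
There is an isometry $\cU$ of $L^2(\R)$ such that, for all $f$ in the domain of $L_0$,
\begin{equation}\label{intertwine}
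(D-i\kappa(\gamma_\infty)_>)\,\cU f=\cU L_0f
\end{equation}
in distributions. In case (I), $\cU$ preserves every $L^2(-\infty,y)$ and every $L^2(y,\infty)$. In case (II), for all $y\in\R$, $\tau\in\C$ and $f\in L^2$,
\begin{align}
f=\tau e_\zeta\text{ on }(y,\infty)\quad&\Longrightarrow\quad\|\cU f\|_{L^2(y,\infty)}\le C|\tau|,\label{right}\\
f=0\text{ on }(-\infty,y)\quad&\Longrightarrow\quad\|\cU f\|_{L^2(-\infty,y)}\le C|\langle e_\zeta,f\rangle|,\label{left}
\end{align}
where $C$ depends only on $\gamma_0$ and $\kappa$.
\end{proposition}

\begin{proof}
Let $W_\pm$ be attached to $\gamma_0$, and $W_\pm^n$ to $\gamma_n$. By Lemma \ref{time} and translation covariance,
\begin{equation}\label{Wn}
U_nW_\pm=W_\pm^n\,e^{i\theta_n(D)} .
\end{equation}
So the norms of $W_+^n\omega(D)$ and $W_-^n\bar\omega(D)$ do not depend on $n$.

\medskip\noindent\emph{Step 1: vectors close to the ranges of both $W_+$ and $W_-$.}
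Put $\Delta=\theta-\theta\circ\sigma$. On each of the four intervals of $\R_*\setminus(-1,1)$, this function is analytic and unbounded, so the zeros of $\Delta'$ are isolated. Remove from $\R_*$ the zeros of $\theta'$, $\Delta'$, $a$ and $a\circ\sigma$. What remains is an open set $\mathcal O$ of full measure.

For $F\in C_c^\infty$ supported in one component of $\mathcal O$, define $p=p_n$ by $\hat p=e^{-i\theta_n}\nu^{-1/2}F$. The function $\nu$ and the vectors $u_n^\pm$, $h_n$ are given by the signs of $\theta'$ and $\Delta'$ on that component:
\[
\begin{array}{cc|cccc}
\theta'&\Delta'&\nu&u_n^+&u_n^-&h_n\\ \hline
+&+&1&p-a^{-1}\sR p&\bar a^{-1}p&p\\
+&-&1+r&p&\nu\bar a^{-1}p+\sR p&p+\sR p\\
-&+&1+r\circ\sigma&\nu a^{-1}p-\sR^*p&p&p-\sR^*p\\
-&-&1&a^{-1}p&p+\bar a^{-1}\sR^*p&p
\end{array}
\]
On $(-1,1)$ we have $\sR p=\sR^*p=0$, and only the sign of $\theta'$ matters. We extend these definitions linearly to $F\in C_c^\infty(\mathcal O)$.

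Lemma \ref{packets} gives, row by row,
\[
W_\pm u_n^\pm=h_n+o(1).
\]
Also $\|h_n\|_2^2\to\frac1{2\pi}\|F\|_2^2$. Indeed $\nu$ normalizes the diagonal terms, and the cross terms contain the nonstationary phase $\theta_n-\theta_n\circ\sigma$.

In the table, a term containing $\sR$ or $\sR^*$ occurs in $u_n^+$ only if $\Delta'>0$, and in $u_n^-$ only if $\Delta'<0$. After multiplication by $e^{i\theta_n(D)}$, such a term is a packet with limiting phase $\Delta\circ\sigma$. Since $\sigma'<0$, we obtain
\begin{equation}\label{split}
e^{i\theta_n(D)}u_n^\pm=(\mu_\pm F)^\vee+c_n^\pm ,
\end{equation}
where $c_n^+$ is a left packet, $c_n^-$ is a right packet, and $^\vee$ is the inverse Fourier transform. The multipliers $\mu_\pm$ can be read from the table. In all four rows,
\begin{equation}\label{mu}
a\,\mu_+\overline{\mu_-}=1 .
\end{equation}
By Remark \ref{outer} and \eqref{rbound}, $\log|\mu_\pm|$ is integrable against $d\xi/(1+\xi^2)$.

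\medskip\noindent\emph{Step 2: convergence.}
Set $g_n[F]=U_nW_+u_n^+$. Let $\hat u\in e^{-i\xi y}(B_rB_0)^{-1}H^2_+$, and apply \eqref{triangular} to $W_+^n$. By Lemma \ref{time}, the residue at a zero $\zeta'$ of multiplicity $k$ equals
\[
U_n\Res_{\zeta'}\big(e^{-i\theta_n}\omega\,\hat u\,\psi|_{t=0}\big).
\]
Its norm is $O(T_n^{k-1}e^{\im\theta_n(\zeta')})$. So the zeros of $B_r$ do not contribute in the limit. The packet $c_n^+$ does not contribute on $(y,\infty)$ either, by Lemma \ref{bounded}. Using \eqref{Wn} and \eqref{split}, we find
\begin{equation}\label{estright}
\limsup_n\|g_n[F]\|_{L^2(y,\infty)}\le C\|\mu_+F/\omega-\hat u\|_2+C|\Res_\zeta\hat u| .
\end{equation}
Since also $g_n[F]=U_nW_-u_n^-+o(1)$, the mirror argument gives, for $\hat u\in e^{-i\xi y}B_lB_0\overline{H^2_+}$,
\begin{equation}\label{estleft}
\limsup_n\|g_n[F]\|_{L^2(-\infty,y)}\le C\|\mu_-F/\bar\omega-\hat u\|_2+C|\Res_{\bar\zeta}\hat u| .
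\end{equation}
The residue terms are absent in case (I).

In \eqref{estright}, take $u=\one_{x<y}(\mu_+F/\omega)^\vee$ and let $y\to+\infty$. Make the symmetric choice in \eqref{estleft}. This shows that $g_n[F]$ is tight in $L^2$. Furthermore, by Lemma \ref{bounded},
\begin{equation}\label{gn}
Dg_n[F]=i\kappa(\gamma_n)_>g_n[F]+g_n[\lambda F].
\end{equation}
The right side is bounded in $L^\infty+L^2$ by \eqref{apriori}. So $g_n[F]$ is precompact in $L^2$. By a diagonal argument and the convergence of the norms in Step 1, we may assume that $g_n[F]$ converges strongly to some $g[F]$ for every $F$. Then $\|g[F]\|_2=\|F^\vee\|_2$.

\medskip\noindent\emph{Step 3: removal of the multipliers.}
Let $E$ be outer in $\C_+$ with $|E|=|\mu_+/\omega|$. Define a unimodular function $\phi$ by the first of the identities
\begin{equation}\label{factor}
\frac{\mu_+}{\omega}=\frac{E\phi}{B_r},\qquad \frac{\mu_-}{\bar\omega}=\overline{E_1}\,B_lB_0\,\phi,\qquad E_1=\frac{B}{a\,\omega^2E}.
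\end{equation}
The second identity follows from \eqref{mu}, and $E_1$ is outer by Remark \ref{outer}.

Define $\cU f=g[F]$ when $\hat f=\phi F$, and extend $\cU$ to an isometry of $L^2$. These $f$ form a core for $L_0$. Since $\gamma_n(x,\cdot)\to\gamma_\infty(x,\cdot)$ weakly in $L^2$, with uniformly bounded norms, \eqref{gn} gives \eqref{intertwine}.

By density, \eqref{estright} gives
\[
\|\cU f\|_{L^2(y,\infty)}\le C\|E\hat f/B_r-\hat u\|_2+C|\Res_\zeta\hat u|
\]
whenever $(1+|E|)\hat f\in L^2$. Now let $\hat f\in e^{-i\xi y}B_0^{-1}H^2_+$. Let $O_k$ be the outer function with modulus $\min(1,k/|E|)$ and $O_k(i)>0$. Then $EO_k$ is bounded and holomorphic. Also $O_k\hat f\to\hat f$ in $L^2$, and $O_k\to1$ in $\C_+$.

Apply the last inequality to $O_k\hat f$, with $\hat u=EO_k\hat f/B_r$, and let $k\to\infty$. This gives
\[
\|\cU f\|_{L^2(y,\infty)}\le C\,|E(\zeta)/B_r(\zeta)|\,|\Res_\zeta\hat f| ,
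\]
with zero on the right in case (I). If $f=\tau e_\zeta$ on $(y,\infty)$, the residue is $-i\tau$, which proves \eqref{right}.

In the same way, \eqref{estleft} and \eqref{factor} give, for $f$ supported in $[y,\infty)$,
\[
\|\cU f\|_{L^2(-\infty,y)}\le C|\Res_{\bar\zeta}(B_0\hat f)|=2\beta C|\langle e_\zeta,f\rangle| ,
\]
again with zero on the right in case (I). In case (II), the polynomial $\theta$ and the splitting of $B$ are determined by $\zeta$ and the sign of $t_n$. So the constants do not depend on the sequence.
\end{proof}

These support properties leave very little freedom for $\cU$.

\begin{proposition}\label{limits}
In case (I), $\gamma_\infty=\Pi$. In case (II),
\[
\gamma_\infty(x,x)=\frac1\pi-\frac{\beta^2}\kappa\sech^2\big(\beta(x-y_0)\big),
\]
where $|y_0|$ is bounded by a constant depending only on $\gamma_0$ and $\kappa$.
\end{proposition}

\begin{proof}
Consider case (II). By \eqref{left}, there is a function $k$ with $\|k\|_2\le C$ such that $\cU f=\langle e_\zeta,f\rangle k$ on $(-\infty,y)$ whenever $f$ vanishes there. Together with \eqref{right} for $\tau=0$, this shows that
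\[
f\longmapsto\cU f-k(x)\int_x^\infty\overline{e_\zeta}f
\]
maps $L^2(I)$ boundedly into itself for every bounded interval $I$. It is therefore multiplication by a function $\Lambda$.

Put $K(x)=\int_{-\infty}^x|k|^2$. On compactly supported functions, $\cU^*\cU$ is the sum of $|\Lambda|^2$ and an integral operator. The kernel of the latter, for $x<y$, is
\[
\big(\overline{\Lambda(x)}k(x)+e_\zeta(x)K(x)\big)\overline{e_\zeta(y)} .
\]
Since $\cU^*\cU=1$, we get
\[
|\Lambda|=1,\qquad k=-\Lambda e_\zeta K,\qquad K'=e^{-2\beta x}K^2 .
\]
The solution $K=0$ contradicts \eqref{right} as $y\to-\infty$, because $e_\zeta\notin L^2(\R)$. Hence
\[
\frac1{K(x)}=c+\frac{e^{-2\beta x}}{2\beta},\qquad c=\|k\|_2^{-2}\ge C^{-2}.
\]
For $f=\one_{x>y}e_\zeta$, we find $\cU f=c\Lambda e_\zeta K$ on $(y,\infty)$. Its squared norm there is $c^2(K(\infty)-K(y))$, which tends to $c$ as $y\to-\infty$. So \eqref{right} gives $c\le C^2$. Writing $c=e^{-2\beta y_0}/(2\beta)$, we obtain the bound on $y_0$.

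We have shown that $\cU=\Lambda(1+\cK)$, where
\[
\cK(x,y)=-e_\zeta(x)K(x)\overline{e_\zeta(y)}\,\one_{y>x}.
\]
In case (I), the same holds with $\cK=0$, directly by Proposition \ref{isometry}.

Insert this formula in \eqref{intertwine} with $f\in C_c^\infty$. It follows first that $\Lambda$ is locally Lipschitz, and then that
\[
(D\Lambda)(1+\cK)+\Lambda[D,\cK]=i\kappa(\gamma_\infty)_>\Lambda(1+\cK)-i\kappa\Lambda(1+\cK)\Pi_> .
\]
Apart from multiplication by $D\Lambda$, every term is an integral operator with locally bounded kernel. Thus $D\Lambda=0$, and we can cancel the constant $\Lambda$.

In case (I), what remains is $(\gamma_\infty)_>=\Pi_>$. In case (II), we evaluate the kernels at $y=x+0$. There the products of two triangular kernels vanish, while $[D,\cK]$ has kernel $-i(\partial_x+\partial_y)\cK$. Hence
\[
\kappa\Big(\gamma_\infty(x,x)-\frac1\pi\Big)=-\frac d{dx}\cK(x,x+0)=\partial_x^2\log K=-\beta^2\sech^2\big(\beta(x-y_0)\big).\qedhere
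\]
\end{proof}

\section{The zeros of $a$ and the proof of Theorem \ref{main}}\label{s5}

Parts (a) and (b) follow from Section \ref{s4} by compactness. Parts (c) and (d) concern only the function $a$.

\begin{proof}[Proof of (a)]
The number of zeros is finite by Remark \ref{outer}. Choose $C$ so that $C\beta_j$ exceeds the multiplicity of $\zeta_j$ for every $j$. Any sequence with $|t_n|\to\infty$ and $|x_n-2v_jt_n|\ge C\log|t_n|$ for all $j$ then has a subsequence in case (I). By Proposition \ref{limits}, $\gamma_n\to\Pi$ locally uniformly along a further subsequence. This proves the claim.
\end{proof}

\begin{proof}[Proof of (b)]
Every sequence $x_n=2v_jt_n$ with $|t_n|\to\infty$ has a subsequence in case (II). So, for the topology of local uniform convergence, all limit points of $\rho(t,2v_jt+\cdot)$ lie in a compact family
\[
\big\{-\kappa^{-1}\beta_j^2\sech^2(\beta_j(\cdot-y_0)):|y_0|\le C\big\}.
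\]
Fix a metric for this topology, and let $y_j(t)$ be the parameter of a nearest member of the family. The distance to that member tends to zero.

Now take any $(t_n,x_n)$ with $|t_n|\to\infty$. Along a subsequence, either $x_n-2v_jt_n$ is bounded for one $j$, or all these quantities tend to $\pm\infty$. The second alternative is case (I), because the zeros are simple. In both alternatives, the function in \eqref{resolution} tends to zero at $(t_n,x_n)$. This proves the case $p=\infty$. Interpolation with the $L^2$ bound in \eqref{apriori} gives the others.
\end{proof}

\begin{proof}[Proof of (c)]
Suppose that sufficiently many seminorms of $A$ and $M$ are at most $\varepsilon\le1$. The bounds for $P$, $\tilde P$ and $m$ in the proof of Proposition \ref{jost} then gain a factor $\varepsilon$. Fix small closed half-discs around $\pm\xi_0$. Outside them, \eqref{fbounds} and \eqref{ab} give $|a-1|\le C\varepsilon$. Inside them, $\lambda'a-\lambda'$ is $O(\varepsilon)$ in $C^1$, and $\pm\lambda''(\pm\xi_0)>0$. For small $\varepsilon$, the function $\lambda'a$ is therefore injective on each half-disc, with nonvanishing derivative. So $\gamma_0$ is regular, and $a$ has at most one zero, necessarily simple, near each of $\pm\xi_0$.

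For the examples, take $\gamma_0=\Pi+s|\varphi\rangle\langle\varphi|$, with $\|\varphi\|_2=1$, $\hat\varphi\in C_c^\infty(\R_*)$ and $s$ small. By \eqref{fhat}, near $\pm\xi_0$,
\[
\lambda'a=\lambda'+is\,I(\xi)+O(s^2),\qquad I(\xi)=\frac\kappa{2\pi}\int\frac{|\hat\varphi(p)|^2}{\xi-p}\,dp .
\]
A zero near $\pm\xi_0$ must thus have the form
\[
\pm\xi_0-is\,\frac{I(\pm\xi_0)}{\lambda''(\pm\xi_0)}+O(s^2).
\]
If $sI(\pm\xi_0)/\lambda''(\pm\xi_0)$ is positive, there is no such zero in $\C_+$. If it is negative, Rouch\'e's theorem provides one. The following choices are admissible and give the stated values of $N$:
\begin{itemize}
\item $s<0$ and $\hat\varphi$ supported in $(-1,1)$ give $N=2$;
\item $s>0$ and $\hat\varphi$ supported in $(\xi_0,\infty)$ give $N=1$;
\item $s>0$ and $\hat\varphi$ supported in $(1,\xi_0)$ give $N=0$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of (d)]
For $s\in[0,1]$, the operator $\Pi+sQ$ lies between $0$ and $1$. It has the form \eqref{adm} with kernels $sA$ and $(s-s^2)A\Pi A^*+sM$, so it is admissible. Let $F(\xi,s)$ be its function $\lambda'a$. By \eqref{volterra}, $F$ is entire in $s$ and jointly smooth for $\xi\in\R\setminus\{\pm1\}$, and $F(\xi,0)=\lambda'(\xi)$.

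Since $\partial_\xi F(\pm\xi_0,0)\ne0$, only finitely many $s\in[0,1]$ give a zero of infinite order at $\pm\xi_0$. For $\xi\in\R_*$, the function $F(\xi,\cdot)$ is not identically zero. Let $Z_k$ be the set of $(\xi,s)\in\R_*\times[0,1]$ at which $F$ vanishes to infinite order in $\xi$ and to exact order $k\ge1$ in $s$. It is enough to show that each $Z_k$ projects to a null set of values of $s$.

By the implicit function theorem for $\partial_s^{k-1}F$, the set $Z_k$ is locally contained in a smooth graph $s=S(\xi)$. Its isolated points are countable. Suppose that distinct points $(\xi_n,s_n)\in Z_k$ converge to $(\xi,s)\in Z_k$. Taylor's formula in the second variable at $s_n$ gives
\[
c\,|s-s_n|^k\le|F(\xi_n,s)|=O(|\xi_n-\xi|^{2k}).
\]
Hence $S'(\xi)=0$. By Sard's theorem, the critical values of $S$ form a null set. This completes the proof.
\end{proof}

\end{document}
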